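\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{D}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\bl}{\bar\lambda}
\newcommand{\df}{\coloneqq}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\ind}{ind}

\title[The first two eigenvalues of the sphere]{The range of the first two Laplace eigenvalues on the sphere}
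\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the set of values taken by the first two area-normalized Laplace eigenvalues of a Riemannian metric on the two-sphere. Its upper boundary joins the extremal configurations of Hersch and Nadirashvili. We prove that every point of this curve is attained, and only by smooth metrics of revolution. These metrics come from minimal spheres in ellipsoids, which are explicit spheroids along one arc and are non-planar along the other. This reduces the maximization of any combination of the two eigenvalues, increasing in the second one, to a one-dimensional problem. We also obtain a nonlinear refinement of Hersch's inequality for three eigenvalues, which is sharp for an open set of eigenvalue ratios.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A sharp bound for one eigenvalue gives little information on how this eigenvalue constrains the next. The complete information is the joint range of the two. For the Dirichlet Laplacian on planar domains, this range was explored numerically by Wolf and Keller \cite{WK}. This paper deals with the same question on the sphere. For a smooth Riemannian metric $g$ on $\Sp^2$, let $0=\lambda_0<\lambda_1(g)\le\lambda_2(g)\le\cdots$ be the eigenvalues of $\Delta_g$, and set $\bl_k(g)\df\lambda_k(g)\Area(g)$. The closest earlier results are the following.

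\begin{itemize}
\item \textit{First eigenvalue.} Hersch \cite{Hersch} proved that
\begin{equation}\label{eq:hersch}
\frac1{\bl_1}+\frac1{\bl_2}+\frac1{\bl_3}\ge\frac3{8\pi}.
\end{equation}
In particular $\bl_1\le8\pi$, with equality only for round metrics.
\item \textit{Second eigenvalue.} Nadirashvili \cite{Nad} and Petrides \cite{P14} proved that $\sup\bl_2=16\pi$. The supremum is approached by two round spheres joined by a thin neck. Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP} showed that $\sup\bl_k=8\pi k$ for all $k$.
\item \textit{Combinations of eigenvalues.} Petrides \cite{P23} developed an existence theory for combinations and related their critical metrics to minimal surfaces in ellipsoids. Petrides and Tewodrose \cite{PT} placed this correspondence in a general non-smooth framework and proved a converse.
\item \textit{Minimal spheres in ellipsoids.} Non-planar embedded minimal spheres in elongated three-dimensional ellipsoids were found by Haslhofer and Ketover \cite{HK} through min-max theory, by Bettiol and Piccione \cite{BP} through bifurcation among surfaces of revolution, and by Petrides \cite{Pnp} through the optimization of combinations of $\bl_1$ and $\bl_2$.
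\end{itemize}

The Euler--Lagrange equation does not tell which critical metrics are optimal. As far as we know, the optimal metrics between Hersch's and Nadirashvili's configurations had not been identified, and were not known to be rotationally symmetric. Our main result is the following.

\begin{theorem}\label{th:range}
There is a decreasing homeomorphism $\mathsf f:(0,8\pi]\to[8\pi,16\pi)$ such that
\[
\big\{(\bl_1(g),\bl_2(g))\big\}_g=\big\{(s_1,s_2)\,:\,0<s_1\le8\pi,\ s_1\le s_2\le\mathsf f(s_1)\big\},
\]
where $g$ runs over all smooth metrics on $\Sp^2$. Every metric satisfying $\bl_2(g)=\mathsf f(\bl_1(g))$ is a metric of revolution.
\end{theorem}

Let us call such metrics \emph{optimal}. To describe them, we associate with positive numbers $a_1,\dots,a_n$ the ellipsoid
\[
\cE(a_1,\dots,a_n)\df\Big\{\xi\in\R^n:\sum a_i\xi_i^2=1\Big\}.
\]
For $\alpha\in(0,1]$, we let $m(\alpha)$ be the value of the one-dimensional maximization problem of Definition \ref{def:adm}.

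\begin{theorem}\label{th:structure}
The graph of $\mathsf f$ is the curve $\{(\alpha m(\alpha),m(\alpha)):0<\alpha\le1\}$. Moreover, there exists $\alpha_*\in(0,1)$ such that the following holds. Let $g$ be an optimal metric, scaled so that $\lambda_2(g)=1$, with $\lambda_1(g)=\alpha<1$. Then there is a conformal minimal embedding by eigenfunctions
\[
\Phi:(\Sp^2,g)\to\cE(\alpha,1,1,1)
\]
onto a surface of revolution of area $m(\alpha)/2$.
\begin{enumerate}
\item If $\alpha\ge\alpha_*$, then $\Phi(\Sp^2)$ is the planar spheroid $\cE(\alpha,1,1)$, the metric $g$ is unique up to isometry, and
\begin{equation}\label{eq:explicit}
m(\alpha)=4\pi\left(1+\frac{\arccos\sqrt\alpha}{\sqrt{\alpha(1-\alpha)}}\right).
\end{equation}
\item If $\alpha<\alpha_*$, then $\Phi(\Sp^2)$ lies in no hyperplane, $\lambda_2(g)=\lambda_3(g)=\lambda_4(g)$, and $m(\alpha)$ is strictly smaller than the right-hand side of \eqref{eq:explicit}.
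\end{enumerate}
\end{theorem}

The threshold $\alpha_*$ is determined by an explicit Sturm--Liouville problem, see Lemma \ref{lem:threshold}. For combinations of eigenvalues, we immediately get:

\begin{cor}
Let $F:(0,\infty)^2\to\R$ be strictly increasing in its second variable. Then
\[
\sup_gF(\bl_1(g),\bl_2(g))=\sup_{0<\alpha\le1}F(\alpha m(\alpha),m(\alpha)),
\]
and every maximizer is either round or, after scaling, one of the metrics of Theorem \ref{th:structure}.
\end{cor}

The explicit arc \eqref{eq:explicit} belongs to a two-parameter family of sharp inequalities. Each ellipsoid $\cE(a)\subset\R^3$ carries a conformal metric $g_a$ for which the coordinates are eigenfunctions with eigenvalues $a_1,a_2,a_3$, see Section \ref{sec:eigenmaps}.

\begin{theorem}\label{th:three}
Let $0<a_1\le a_2\le a_3$, and let $g$ be a metric on $\Sp^2$ such that $\lambda_i(g)\ge a_i$ for $i=1,2,3$. Then
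\begin{equation}\label{eq:three}
\Area(g)\le2\Area\cE(a_1,a_2,a_3).
\end{equation}
Equality forces $g$ to be isometric to $g_a$. If $a_3/a_1$ is close enough to $1$, then $g_a$ satisfies the hypothesis and realizes the equality.
\end{theorem}

Bounding the area of $\cE(a)$ by the energy of its linear parametrization gives $2\Area\cE(a)\le\frac{8\pi}3\sum a_i^{-1}$. Thus \eqref{eq:three} implies \eqref{eq:hersch}.

\medskip

The main difficulty is the symmetry statement. We do not rearrange the metric. Instead, we test an arbitrary metric against maps which are rotationally equivariant with respect to some pair of poles. The components of such a map are of two kinds. The rotating component must satisfy two complex orthogonality conditions, and these are met by choosing the two poles. The invariant components are handled by choosing the profile curve. No explicit family of profiles is needed: Morse theory shows that the profiles whose energy is at most slightly above the value of the \emph{one-dimensional} problem form a space with no homology in low degrees. This is enough for a Borsuk--Ulam argument.

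Two ingredients come from the min-max characterization of $\sup\bl_1$ and $\sup\bl_2$ by Karpukhin and Stern \cite{KS}. These are the Ginzburg--Landau relaxation, and the use of many coordinates to turn a Morse index bound into a spectral one. The use of conformal transformations to achieve orthogonality goes back to \cite{Hersch}.

Some questions remain open. For $\alpha<\alpha_*$, we obtain neither a closed formula for $m(\alpha)$ nor uniqueness of the optimal metric. The symmetry argument is specific to two eigenvalues, and Theorem \ref{th:three} gives only a part of the boundary of the range of $(\bl_1,\bl_2,\bl_3)$.

\medskip

Section \ref{sec:prelim} collects preliminary material. In Section \ref{sec:theory}, we build the test maps. In Section \ref{sec:three}, we prove Theorem \ref{th:three} and define $\alpha_*$. In Section \ref{sec:optimal}, we prove existence and symmetry of optimal metrics. Section \ref{sec:range} completes the proofs of Theorems \ref{th:range} and \ref{th:structure}.

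\section{Preliminaries}\label{sec:prelim}

By uniformization, we may assume that all metrics on $\Sp^2$ are conformal to the round one. We fix $\alpha\in(0,1]$ and set
\begin{equation}\label{eq:M}
\begin{aligned}
M(\alpha)&\df\sup\{\Area(g):\lambda_1(g)\ge\alpha,\ \lambda_2(g)\ge1\}\\
&\phantom{:}=\sup_g\min\{\bl_1(g)/\alpha,\ \bl_2(g)\}.
\end{aligned}
\end{equation}
Homology and cohomology are taken with coefficients in $\Z_2$.

\subsection{The one-dimensional problem}

Away from its poles, a metric of revolution reads $V(t)(\di t^2+\di\varphi^2)$ on the cylinder $\R\times\R/2\pi\Z$. Let $\cD$ be the space of functions in $H^1_{\rm loc}(\R)$ that are constant near $-\infty$ and near $+\infty$. For a finite measure $V\ge0$ on $\R$ and $s>0$, define
\begin{align*}
Q_s(h)&\df\int h'^2\di t-s\int h^2\di V&&\text{for }h\in\cD,\\
Q^*(h)&\df\int(h'^2+h^2)\di t-\int h^2\di V&&\text{for }h\in H^1(\R).
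\end{align*}
For vector-valued functions, we sum over the components. The index of a quadratic form is the largest dimension of a subspace on which it is negative definite.

\begin{D}\label{def:adm}
We say that $V$ is \emph{admissible} if $\ind Q_\alpha\le1$, $\ind Q_1\le2$ and $Q^*\ge0$. We set
\[
m(\alpha)\df\sup\{2\pi V(\R):V\text{ admissible}\}.
\]
\end{D}

By separation of variables, a smooth metric of revolution is admissible if and only if $\lambda_1\ge\alpha$ and $\lambda_2\ge1$. Indeed, the eigenvalues with non-zero angular frequency are double, so none of them can be less than $1$ when $\lambda_2\ge1$. The round metric shows that $m(\alpha)\ge8\pi$.

\begin{lemma}\label{lem:measure}
The number $m(\alpha)$ is finite and is attained by an admissible measure.
\end{lemma}

\begin{proof}
Let $V$ be admissible, and translate it so that $0$ is a median. Testing $Q^*$ with $e^{-\mathrm{dist}(\cdot,I)}$ gives $V(I)\le3$ for every closed interval $I$ of length $1$.

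For $L>0$, consider the two continuous functions which equal $1$ on $(-\infty,0]$ and on $[L,\infty)$ respectively, decrease linearly to $0$ at $L/2$, and vanish on the other side of $L/2$. They are $Q_\alpha$-orthogonal, so $Q_\alpha$ is non-negative on one of them. This yields
\[
\min\big\{V(\R)/2,\ V([L,\infty))\big\}\le\frac2{\alpha L},
\]
and the same holds with $(-\infty,-L]$ in place of $[L,\infty)$. Taking $L=1$ gives $V(\R)\le6+4/\alpha$. Taking $L$ large shows that maximizing sequences are tight. Finally, admissibility passes to narrow limits, because all test functions are bounded and continuous.
\end{proof}

\subsection{Maps into ellipsoids}\label{sec:eigenmaps}

Let $g=\rho g_0$. Assume that $\Delta_gU_i=a_iU_i$ for all $i$ and that $\sum a_iU_i^2=1$. Then $U$ is a harmonic map into $\cE(a)$. Applying $\Delta_{g_0}$ to the constraint, and integrating by parts, we find
\begin{equation}\label{eq:rho}
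\rho=\frac{\sum a_i|\nabla U_i|^2_{g_0}}{\sum a_i^2U_i^2},\qquad\Area(g)=\int|\nabla U|^2.
\end{equation}
Conversely, let $g_0$ be the induced metric of $\cE(a)\subset\R^3$ and $U$ the inclusion. The vector $\Delta_{g_0}U$ is normal to $\cE(a)$, hence proportional to $(a_iU_i)_i$. Thus \eqref{eq:rho} defines a smooth metric $g_a=\rho g_0$ such that $\Delta_{g_a}U_i=a_iU_i$ and $\Area(g_a)=2\Area\cE(a)$. These are the critical metrics attached to planar ellipsoids in \cite{P23,PT}.

For vectors $x,z,r$ of any dimensions, we set
\[
q(x,z,r)\df\alpha|x|^2+|z|^2+|r|^2.
\]
A \emph{profile} is a map $c=(x,z,R)\in H^1_{\rm loc}(\R;\R^9\times\R^9\times[0,\infty))$ with finite energy
\[
I(c)\df\int_\R(|c'|^2+R^2)\di t.
\]
The map $U(t,\varphi)=(x(t),z(t),R(t)e^{i\varphi})$ then satisfies $\int|\nabla U|^2=2\pi I(c)$.

\begin{lemma}\label{lem:regular}
Let $V\ge0$ be a non-zero finite measure and $c$ a profile with $q(c)\equiv1$, such that
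\begin{equation}\label{eq:ode}
-x''=\alpha Vx,\qquad-z''=Vz,\qquad-R''+R=VR
\end{equation}
in the sense of distributions. Then $R>0$, the metric $V(\di t^2+\di\varphi^2)$ extends to a smooth Riemannian metric on $\Sp^2$, and $U$ extends to a conformal minimal immersion of $\Sp^2$ into the ellipsoid $\{q=1\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:ode}, $c'$ has locally bounded variation. Differentiating $q(c)=1$ twice gives the equality of measures
\[
(\alpha^2|x|^2+|z|^2+R^2)\,V=(\alpha|x'|^2+|z'|^2+R'^2+R^2)\di t.
\]
The factor on the left is at least $\alpha$. Hence $V$ has a locally bounded density, and $V$ and $c$ are smooth by bootstrapping.

If $R\equiv0$, then $c'\cdot c''=-\frac12Vq(c)'=0$. The speed $|c'|$ is then constant, hence zero since $I(c)<\infty$. This gives $V=0$, which is excluded. So $R$ is a non-zero, non-negative solution of a linear second order equation. Therefore $R>0$, and then $V>0$.

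The map $U$ is harmonic with finite energy, so it extends smoothly across the poles \cite[Theorem 3.6]{SU}. By \eqref{eq:rho}, the conformal factor of the metric extends smoothly as well. Near a pole, $Re^{i\varphi}$ is a non-zero solution of a Schr\"odinger equation with smooth potential. Its leading Taylor term is thus a non-zero harmonic polynomial, which has degree one by equivariance. Hence $\di U\ne0$ and $\rho>0$ at the poles. Lastly, a harmonic map defined on $\Sp^2$ is conformal.
\end{proof}

\subsection{Euler classes}\label{sec:euler}

Let $G$ be a compact Lie group, $(Y,Y_0)$ a pair of $G$-spaces and $W$ a real representation of dimension $d$. An equivariant map $s:Y_0\to W\setminus\{0\}$ has a relative Euler class $e(s)\in H^d_G(Y,Y_0)$ in Borel cohomology, namely the pull-back of the Thom class by any equivariant extension $Y\to W$. We use the following standard properties.

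\begin{enumerate}
\item[(E1)] The class $e(s)$ is natural and depends only on the equivariant homotopy class of $s$. It vanishes if $s$ has a nowhere vanishing equivariant extension.
\item[(E2)] If $W'$ is another representation, then $e(s\oplus0)$ is the product of $e(s)$ with the top Stiefel--Whitney class of $W'$.
\item[(E3)] Assume that $Y$ is a compact manifold, that $Y_0$ is its boundary or (when $Y$ is closed) a closed submanifold, and that $G$ acts freely on $Y\setminus Y_0$ with a quotient of dimension $d$. If some extension of $s$ vanishes transversally on exactly one orbit, then $e(s)\ne0$.
\item[(E4)] If $\cX$ is a non-empty $G$-space with $\tilde H^j(\cX)=0$ for $j<d$, then the map $H^k_G(Y,Y_0)\to H^k_G(\cX\times Y,\cX\times Y_0)$ is injective for $k\le d$.
\end{enumerate}

The last one follows from the Serre spectral sequence of the Borel fibration with fiber $\cX$: no non-zero differential can reach the bottom row in degree at most $d$.

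\section{Theoretical part}\label{sec:theory}

\subsection{A penalized energy}

For $T\ge1$, consider the Hilbert space
\[
\cH_T\df H^1([-T,T];\R^9)\times H^1([-T,T];\R^9)\times H^1(\R;\R^{33}).
\]
For $u=(x,z,r)\in\cH_T$, we extend $x$ and $z$ continuously by constants outside $[-T,T]$, and we set
\[
E_T(u)\df\int_\R\big(|u'|^2+|r|^2\big)\di t+\frac T2\int_{-T}^T(1-q(u))^2\di t.
\]
The functional $E_T$ is smooth and coercive, and its gradient is a compact perturbation of twice the identity. Hence it satisfies the Palais--Smale condition and its Hessians are Fredholm. The profile
\[
c_u\df(x,z,|r|)
\]
satisfies $q(c_u)=q(u)$ and $I(c_u)\le E_T(u)$.

The dimensions $9$ and $33$ are chosen so that the index bound in the next lemma exceeds the number of orthogonality conditions used later, which is $3\cdot9+4=31$.

\begin{lemma}\label{lem:index}
The critical set of $E_T$ is compact. Every critical point $u$ with $2\pi E_T(u)>m(\alpha)$ has Morse index at least $32$.
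\end{lemma}

\begin{proof}
Let $u$ be critical and set $V\df T(1-q(u))\mathbf 1_{[-T,T]}$. Then
\[
-x''=\alpha Vx,\qquad-z''=Vz,\qquad-r''+r=Vr,
\]
with $x'=z'=0$ and $r'=\mp r$ at $t=\pm T$.

\textbf{Step 1.} We show that $V\ge0$. On $[-T,T]$, we have
\[
\tfrac12q(u)''=\alpha|x'|^2+|z'|^2+|r'|^2+|r|^2-V(\alpha^2|x|^2+|z|^2+|r|^2),
\]
which is positive wherever $q(u)>1$. So $q(u)$ has no interior maximum greater than $1$. It has no such maximum at $\pm T$ either, since $\pm q(u)'(\pm T)=-2|r(\pm T)|^2\le0$. Thus $0\le V\le T$. Testing the equations against $u$, we get
\begin{equation}\label{eq:level}
E_T(u)=\int Vq(u)\di t+\frac12\int V(1-q(u))\di t\le\int V\di t\le2T^2.
\end{equation}
Together with the Palais--Smale condition, this proves compactness.

\textbf{Step 2.} We bound the index from below. Each of the three scalar boundary value problems has at most a one-dimensional space of solutions. Therefore $x$, $z$ and $r$ each take their values in a fixed line. The Hessian in the direction $v=(\xi,\zeta,\eta)$ is given by
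\[
\tfrac12E_T''(u)(v,v)=Q_\alpha(\xi)+Q_1(\zeta)+Q^*(\eta)+2T\int_{-T}^T(\alpha x\cdot\xi+z\cdot\zeta+r\cdot\eta)^2\di t.
\]
The last term vanishes when $\xi,\zeta,\eta$ are orthogonal to the three lines. As $V$ is supported in $[-T,T]$, the index of $Q_s$ is the same on $\cD$ and on $H^1([-T,T])$. Hence
\begin{equation}\label{eq:index}
\ind E_T''(u)\ge8(\ind Q_\alpha+\ind Q_1)+32\ind Q^*.
\end{equation}

If $2\pi E_T(u)>m(\alpha)$, then $V$ is not admissible, by \eqref{eq:level}. In particular $V\neq0$, so that $1\le\ind Q_\alpha\le\ind Q_1$. The failure of any of the three conditions of Definition \ref{def:adm} then makes the right-hand side of \eqref{eq:index} at least $32$.
\end{proof}

\subsection{Topology of a sublevel set}

Define
\[
\cX_T\df\{u\in\cH_T:E_T(u)<\ell_T\},\qquad\ell_T\df\frac{m(\alpha)}{2\pi}+\frac1T.
\]
This set is invariant under the group $\Z_2^{18}$ of sign changes of the components of $x$ and $z$, and under the reflection $t\mapsto-t$.

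\begin{prop}\label{prop:acyclic}
The set $\cX_T$ is non-empty and $\tilde H^j(\cX_T)=0$ for $j\le30$. Moreover,
\begin{equation}\label{eq:delta}
\delta_T\df\sup_{u\in\cX_T}\ \max_{[-T,T]}|1-q(u)|\longrightarrow0\qquad\text{as }T\to\infty.
\end{equation}
\end{prop}

\begin{proof}
Since $\cH_T$ is contractible, it is enough for the first claim to prove that $H_j(\cH_T,\cX_T)=0$ for $j\le31$. The boundary of a relative cycle is compact, so it lies in $\{E_T\le\ell_T-4\varepsilon\}$ for some $0<\varepsilon<1/(5T)$.

We use the Marino--Prodi theorem \cite{MP}: a smooth Palais--Smale functional with compact critical set and Fredholm Hessians can be approximated in $\mathcal C^2$ by Palais--Smale functionals with finitely many critical points, all non-degenerate and arbitrarily close to the original critical set. Let $\tilde E$ be such an approximation with $|\tilde E-E_T|<\varepsilon$, and let $\ell\in(\ell_T-3\varepsilon,\ell_T-2\varepsilon)$ be a regular value of $\tilde E$. Then
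\[
\{E_T\le\ell_T-4\varepsilon\}\subset\{\tilde E\le\ell\}\subset\cX_T.
\]
If the approximation is close enough, then Lemma \ref{lem:index} and the lower semicontinuity of the index show that all critical points of $\tilde E$ above level $\ell$ have index at least $32$. By Morse theory, $H_j(\cH_T,\{\tilde E\le\ell\})=0$ for $j\le31$. So the cycle is trivial.

For $u\in\cX_T$, the function $\sqrt{q(u)}$ is $\frac12$-H\"older with constant $\sqrt{\ell_1}$, and $\int_{-T}^T(1-q(u))^2\le2\ell_1/T$. These two bounds imply \eqref{eq:delta}.
\end{proof}

From now on, $T$ is large enough to ensure that $\delta_T<1$.

\subsection{Moving the poles}

Identify $\Sp^2$ with $\C\mathrm P^1$. For unit vectors $p,p'\in\C^2$, consider the meromorphic function
\[
f_{p,p'}([y])\df\frac{\det(y,p)}{\det(y,p')}.
\]
It depends only on the class of $(p,p')$ in the closed $5$-manifold $\cF\df(\Sp^3\times\Sp^3)/U(1)$, where $U(1)$ acts diagonally. We identify the points of $\cF$ with these functions. On the submanifold $\cF_0$ where $p$ and $p'$ are proportional, $f$ is a constant of modulus one. Otherwise $f$ is a M\"obius map with a zero at $[p]$ and a pole at $[p']$.

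The group $O(2)$ acts on $\cF$ through $f\mapsto e^{i\theta}f$ and $f\mapsto1/f$. This action is free on $\cF\setminus\cF_0$.

For a profile $c=(x,z,R)$ and $f\in\cF$, we set $t\df\log|f|$ and
\[
U_{c,f}=(X,Z,Y)\df\Big(x(t),\,z(t),\,R(t)\frac f{|f|}\Big).
\]
If $c$ is bounded and $f\notin\cF_0$, then $U_{c,f}\in H^1(\Sp^2)$ and, by conformal invariance,
\begin{equation}\label{eq:energy}
\int_{\Sp^2}|\nabla U_{c,f}|^2=2\pi I(c).
\end{equation}
Since $|f|$ is the ratio of the chordal distances to $[p]$ and $[p']$, the set $\{|t|>T\}$ is contained in two discs of chordal radius $2e^{-T}$. Thus, for any metric $g$,
\begin{equation}\label{eq:caps}
\sup_{f\in\cF}v_g(\{|t|>T\})\longrightarrow0\qquad\text{as }T\to\infty.
\end{equation}

The next proposition is the heart of the paper.

\begin{prop}\label{prop:test}
Let $g$ be any metric on $\Sp^2$ and $w$ a first eigenfunction. There exist $u\in\cX_T$ and $f\in\cF\setminus\cF_0$ such that the components of $U_{c_u,f}=(X,Z,Y)$ satisfy
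\[
X\perp1,\qquad Z\perp1,w,\qquad Y\perp1,w\qquad\text{in }L^2(v_g).
\]
\end{prop}

\begin{proof}
Define $\Psi:\cX_T\times\cF\to W\df\R^9\times\R^9\times\R^9\times\C\times\C$ by
\[
\Psi(u,f)\df\frac1{\Area(g)}\int_{\Sp^2}(X,\,Z,\,Zw,\,Y,\,Yw)\di v_g.
\]
This map is continuous by dominated convergence. Indeed, $\cH_T$ embeds into the bounded continuous functions, and convergence in $\cF$ implies almost everywhere convergence on $\Sp^2$.

Let $G\df\Z_2^{18}\times O(2)$. The first factor acts by sign changes on $\cX_T$ and on the first three factors of $W$. The group $O(2)$ acts on $\cF$ as above and on $\C\times\C$ by rotations and conjugation. On $\cX_T$, its rotations act trivially and its reflections act by $t\mapsto-t$. Replacing $(u,f)$ by $(u(-\,\cdot),1/f)$ turns $(X,Z,Y)$ into $(X,Z,\overline Y)$. Hence $\Psi$ is $G$-equivariant.

\textbf{Step 1.} We identify the values of $\Psi$ on $\cX_T\times\cF_0$. There $t\equiv0$, and since $w\perp1$,
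\[
\Psi(u,f)=(x(0),\,z(0),\,0,\,|r(0)|f,\,0).
\]
This is non-zero because $q(u(0))\ge1-\delta_T>0$. Since $|r(0)|\ge0$, the segment from this vector to $s_0(f)\df(0,0,0,f,0)$ avoids the origin. By (E1), the relative Euler class of $\Psi$ is the pull-back of
\[
e(s_0)\in H^{31}_G(\cF,\cF_0).
\]

\textbf{Step 2.} We show that $e(s_0)\ne0$. As $\Z_2^{18}$ acts trivially on $\cF$, we have
\[
H^*_G(\cF,\cF_0)=\Z_2[\sigma_1,\dots,\sigma_9,\tau_1,\dots,\tau_9]\otimes H^*_{O(2)}(\cF,\cF_0).
\]
By (E2), $e(s_0)=\prod_i\sigma_i\tau_i^2\otimes e_4$, where $e_4\in H^4_{O(2)}(\cF,\cF_0)$ is the class of $f\mapsto(f,0)\in\C^2$. Consider the $O(2)$-equivariant map
\[
\cF\ni f_{p,p'}\longmapsto\big(p_1\overline{p_1'}+p_2\overline{p_2'},\ p_1\overline{p_1'}-p_2\overline{p_2'}\big)\in\C^2.
\]
On $\cF_0$, its first component equals $f$, so it is linearly homotopic there to $(f,0)$ through nowhere vanishing maps. It vanishes exactly when $\{[p],[p']\}=\{[1:0],[0:1]\}$, that is, on a single $O(2)$-orbit. For $p$ and $p'$ positively proportional to $(1,a)$ and $(b,1)$, it is a positive multiple of $(\bar b+a,\bar b-a)$. So the zero is transverse, and $e_4\ne0$ by (E3).

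\textbf{Step 3.} We conclude. By Proposition \ref{prop:acyclic} and (E4), the pull-back of $e(s_0)$ to $(\cX_T\times\cF,\cX_T\times\cF_0)$ is non-zero. By (E1), $\Psi$ has a zero. This zero lies outside $\cX_T\times\cF_0$ by Step 1.
\end{proof}

\section{Three eigenvalues and planar ellipsoids}\label{sec:three}

\subsection{The ellipsoid inequality}

\begin{proof}[Proof of Theorem \ref{th:three}]
Let $K\cong\Z_2^2$ be the group of diagonal matrices in $SO(3)$. It acts conformally on $\cE(a)$. All Klein four-subgroups of the M\"obius group are conjugate, and the normalizer of $K$ induces all its automorphisms. So there is a $K$-equivariant conformal diffeomorphism $\iota:\Sp^2\to\cE(a)$.

For $b$ in the open unit ball $B\subset\R^3$, let
\[
\gamma_b(y)\df b+(1-|b|^2)\frac{y+b}{|y+b|^2}
\]
be the usual conformal dilation of $\Sp^2$. For $|b|=1$, set $\gamma_b\equiv b$. Let $w_1,w_2$ be orthogonal eigenfunctions for $\lambda_1(g)$ and $\lambda_2(g)$. For $(A,b)\in SO(3)\times\overline B$, set $U\df\iota\circ A\circ\gamma_b$ and
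\[
\Psi(A,b)\df\frac1{\Area(g)}\int_{\Sp^2}(U,\ U_2w_1,\ U_3w_1,\ U_3w_2)\di v_g\in\R^3\times\R^3.
\]
This map is continuous, and it is equivariant when $K$ acts on $A$ from the left. For $|b|=1$, it equals $(\iota(Ab),0)$.

The quotient $N\df K\backslash SO(3)$ is a closed connected $3$-manifold. Since $\iota$ is a diffeomorphism, the Euler class of $\iota(Ab)$ is the generator of $H^3(N\times\overline B,N\times\partial B)\cong\Z_2$. The last three components of $\Psi$ transform like $(A_{21},A_{31},A_{32})$. This triple vanishes exactly on $K$, and transversally. So the corresponding bundle over $N$ has non-zero top Stiefel--Whitney class. By (E1), (E2) and the K\"unneth formula, $\Psi$ has a zero with $|b|<1$.

At this zero, $U$ is a conformal diffeomorphism onto $\cE(a)$, and $U_i$ is orthogonal to the first $i$ eigenfunctions, constants included. Hence
\[
2\Area\cE(a)=\sum_i\int|\nabla U_i|^2\ge\sum_ia_i\int U_i^2\di v_g=\Area(g).
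\]
In case of equality, $\Delta_gU_i=a_iU_i$ for each $i$, and $g=U^*g_a$ by \eqref{eq:rho}.

Finally, for $a=(1,1,1)$ the metric $g_a$ is round, with $\lambda_1=\lambda_2=\lambda_3=1$ and $\lambda_4=3$. By continuity of the spectrum and scaling, $\lambda_i(g_a)=a_i$ for $i\le3$ whenever $a_3/a_1$ is close to $1$.
\end{proof}

\begin{rem}
If a closed surface $(\Sigma,g)$ has a conformal map of degree $d$ onto $\Sp^2$, we may precompose the test maps with it. The same proof then gives $\Area(g)\le2d\Area\cE(a)$ whenever $\lambda_i(g)\ge a_i$ for $i\le3$.
\end{rem}

\subsection{The threshold}

We write $g_\alpha\df g_{(\alpha,1,1)}$. Its area is the right-hand side of \eqref{eq:explicit}, by the classical formula for the area of a prolate spheroid.

\begin{lemma}\label{lem:threshold}
There exists $\alpha_*\in(0,1)$ such that $g_\alpha$ is admissible if and only if $\alpha\ge\alpha_*$.
\end{lemma}

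\begin{proof}
Parametrize the spheroid by $x=\alpha^{-1/2}\cos s$ and $R=\sin s$. With $\omega\df(\alpha^{-1}\sin^2s+\cos^2s)^{1/2}$, we have
\[
\di t=\frac{\omega}{\sin s}\di s,\qquad V=\frac{(1+\omega^2)\sin^2s}{\alpha\omega^4}.
\]
The function $R$ is positive, so $Q^*\ge0$. The function $x$ has exactly one zero, so $\alpha$ is the first non-zero eigenvalue on rotationally invariant functions, and $\ind Q_\alpha=1$. Hence $g_\alpha$ is admissible if and only if the next invariant eigenvalue $\nu(\alpha)$ is at least $1$.

In the variable $y\df\omega^{-1}\cos s$, the Rayleigh quotient of an invariant function $h$ becomes
\[
\frac{\int_{-1}^1(1-y^2)\,k_\alpha\,h'^2\di y}{\int_{-1}^1(1+k_\alpha^{-1})\,h^2\di y},\qquad k_\alpha(y)\df y^2+\alpha(1-y^2),
\]
and $\nu(\alpha)$ is its third min-max value. Thus $\nu$ is continuous and strictly increasing, with $\nu(1)=3$. Three disjointly supported test functions at scale $\sqrt\alpha$ near $y=0$ show that $\nu(\alpha)=O(\alpha)$ as $\alpha\to0$. We let $\alpha_*$ be the unique solution of $\nu(\alpha_*)=1$.
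\end{proof}

By Theorem \ref{th:three} with $a=(\alpha,1,1)$, we obtain for $\alpha\ge\alpha_*$ that
\begin{equation}\label{eq:planar}
M(\alpha)=\Area(g_\alpha),\ \text{ and $g_\alpha$ is the only maximizer in \eqref{eq:M}, up to isometry.}
\end{equation}
The function $M$ is non-increasing, and $\Area(g_\alpha)>8\pi$ for $\alpha<1$. Therefore
\begin{equation}\label{eq:above}
M(\alpha)>8\pi\qquad\text{for all }\alpha<1.
\end{equation}

\section{Optimal metrics for two eigenvalues}\label{sec:optimal}

\subsection{Symmetry}

\begin{theorem}\label{th:symmetry}
If $\lambda_1(g)\ge\alpha$ and $\lambda_2(g)\ge1$, then $\Area(g)\le m(\alpha)$. In case of equality, $g=V(t)(\di t^2+\di\varphi^2)$ is a metric of revolution, and there is a profile $c$ with $q(c)\equiv1$ solving \eqref{eq:ode}.
\end{theorem}

\begin{proof}
Let $u_T$ and $f_T$ be given by Proposition \ref{prop:test}. Set $c_T\df c_{u_T}$ and $U_T\df U_{c_T,f_T}$. We use \eqref{eq:energy}, the orthogonality conditions, and then \eqref{eq:delta} and \eqref{eq:caps}, to get
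\begin{equation}\label{eq:chain}
m(\alpha)+\frac{2\pi}T\ge\int|\nabla U_T|^2\ge\int q(U_T)\di v_g\ge\Area(g)-o(1).
\end{equation}
This proves the inequality.

Assume that $\Area(g)=m(\alpha)$. The profiles $c_T$ have bounded energy, and they are locally uniformly bounded by \eqref{eq:delta}. The maps $U_T$ have zero mean and bounded energy. So, along a subsequence:
\begin{itemize}
\item $c_T\to c$ locally uniformly, where $c$ is a profile with $q(c)\equiv1$;
\item $f_T\to f$ in $\cF$;
\item $U_T\to U=(X,Z,Y)$ weakly in $H^1$ and strongly in $L^2$.
\end{itemize}
The first two convergences imply that $U_T\to U_{c,f}$ almost everywhere, so $U=U_{c,f}$. The map $U$ inherits the orthogonality conditions and satisfies $q(U)=1$. In particular it is not constant, and thus $f\notin\cF_0$.

By lower semicontinuity, $\int|\nabla U|^2\le\Area(g)=\int q(U)\di v_g$. Each component therefore realizes equality in its variational inequality, that is,
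\[
\Delta_gX=\alpha X,\qquad\Delta_gZ=Z,\qquad\Delta_gY=Y.
\]
Write $g=V(t,\varphi)(\di t^2+\di\varphi^2)$ in the coordinates given by $f=e^{t+i\varphi}$. Formula \eqref{eq:rho} shows that $V$ does not depend on $\varphi$. The equations above then become \eqref{eq:ode}.
\end{proof}

\begin{rem}
The proof applies without change when the conformal factor of $g$ is smooth, non-negative and has isolated zeros. By Lemma \ref{lem:regular}, a metric with such conical singularities never realizes the equality.
\end{rem}

\subsection{Existence}

\begin{theorem}\label{th:existence}
We have $M(\alpha)=m(\alpha)$, and the supremum \eqref{eq:M} is attained by a smooth metric.
\end{theorem}

\begin{proof}
Let $V$ be a maximizing measure, given by Lemma \ref{lem:measure}. By Theorem \ref{th:symmetry}, it is enough to show that $V$ defines a smooth metric.

Let $N_\alpha,N_1\subset\cD$ be negative definite subspaces of maximal dimension for $Q_\alpha$ and $Q_1$. Their dimensions are at most $1$ and $2$, and each form is non-negative on the corresponding orthogonal complement. We look for $u\in\cX_T$ such that the components of $x$ are $Q_\alpha$-orthogonal to $N_\alpha$, and those of $z$ are $Q_1$-orthogonal to $N_1$. These conditions describe the zeros of a $\Z_2^{18}$-equivariant map into a representation of dimension at most $27$. The top Stiefel--Whitney class of this representation is a monomial in the $\sigma_i$ and $\tau_i$, hence it is non-zero. By Proposition \ref{prop:acyclic}, (E4) and (E1), such a point $u_T$ exists.

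Write $c_{u_T}=(x_T,z_T,R_T)$. By \eqref{eq:delta},
\[
Q_\alpha(x_T)+Q_1(z_T)+Q^*(R_T)\le\ell_T-(1-\delta_T)V([-T,T])\longrightarrow0.
\]
The contribution of each component to the left-hand side is non-negative, so it tends to zero.

Any $h\in\mathcal C_c^\infty(\R)$ splits as $h_-+h_+$, with $h_-\in N_\alpha$ and $h_+$ in the $Q_\alpha$-orthogonal complement of $N_\alpha$. The Cauchy--Schwarz inequality on this complement gives, for each component $x_T^i$,
\[
|Q_\alpha(x_T^i,h)|^2=|Q_\alpha(x_T^i,h_+)|^2\le Q_\alpha(x_T^i)\,Q_\alpha(h_+)\longrightarrow0.
\]
The same argument applies to $z_T$ and $R_T$. Along a subsequence, $c_{u_T}$ converges locally uniformly and weakly in $H^1_{\rm loc}$ to a profile with $q\equiv1$. This profile solves \eqref{eq:ode}, and we conclude by Lemma \ref{lem:regular}.
\end{proof}

\subsection{Shape of the maximizers}

\begin{prop}\label{prop:shape}
Let $\alpha<1$, and let $g$ satisfy $\lambda_1(g)\ge\alpha$, $\lambda_2(g)\ge1$ and $\Area(g)=m(\alpha)$. Then $\lambda_1(g)=\alpha$ and $\lambda_2(g)=1$, and $g$ has all the properties listed in Theorem \ref{th:structure}.
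\end{prop}

\begin{proof}
Let $c=(x,z,R)$ be given by Theorem \ref{th:symmetry}. Eigenvalues are simple on rotationally invariant functions. So, after rotations of $\R^9$, we may regard $x$ and $z$ as scalar functions. By Lemma \ref{lem:regular} and \eqref{eq:rho}, the map $\Phi\df(x,z,Re^{i\varphi})$ is a conformal minimal immersion into $\cE(\alpha,1,1,1)$, with area $m(\alpha)/2$ and $R>0$.

If $x\equiv0$, then $\Phi$ is an immersion of $\Sp^2$ into the unit two-sphere, hence a diffeomorphism. This gives $m(\alpha)=8\pi$, against \eqref{eq:above}. Thus $x\not\equiv0$. Now $\alpha$ is an eigenvalue and $1$ is a multiple eigenvalue, so that
\[
\lambda_1(g)=\alpha,\qquad\lambda_2(g)=\lambda_3(g)=1.
\]
Being a first eigenfunction, $x$ changes sign once. Since it has zero mean, the identity $x'(t)=-\alpha\int_{-\infty}^tVx$ shows that it is strictly monotone. Together with $R>0$, this proves that $\Phi$ is an embedding.

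If $z\equiv0$, then $\Phi$ is a conformal diffeomorphism onto the spheroid. By \eqref{eq:rho}, $g$ is then isometric to $g_\alpha$, and Lemma \ref{lem:threshold} forces $\alpha\ge\alpha_*$.

If $z\not\equiv0$, then the four coordinates of $\Phi$ are non-zero, mutually orthogonal, and have zero mean. Hence $\Phi(\Sp^2)$ lies in no hyperplane, and $\lambda_4(g)=1$.

For $\alpha<\alpha_*$, only the second case can occur. As $g$ is then not isometric to $g_\alpha$, Theorem \ref{th:three} gives $m(\alpha)<\Area(g_\alpha)$.

For $\alpha\ge\alpha_*$, the metric $g$ is isometric to $g_\alpha$ by \eqref{eq:planar}. The coordinates of the spheroid provide the required embedding.
\end{proof}

\section{The range}\label{sec:range}

\subsection{The upper boundary}

Theorem \ref{th:existence} and Proposition \ref{prop:shape}, together with Hersch's theorem for $\alpha=1$, give the following statement. For each $\alpha\in(0,1]$, the functional $\min\{\bl_1/\alpha,\bl_2\}$ attains its maximum $m(\alpha)$, and each maximizer satisfies
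\begin{equation}\label{eq:point}
(\bl_1,\bl_2)=(\alpha m(\alpha),m(\alpha)).
\end{equation}

By \eqref{eq:M}, the function $m$ is non-increasing and $\alpha\mapsto\alpha m(\alpha)$ is non-decreasing. In particular both are continuous. Both are strictly monotone: otherwise one metric would be a maximizer for two values of $\alpha$, which contradicts \eqref{eq:point}. We also have $m(1)=8\pi$, and $m(0^+)=\sup\bl_2=16\pi$ by \cite{Nad,P14}. Therefore
\[
\mathsf f(\alpha m(\alpha))\df m(\alpha)
\]
defines a decreasing homeomorphism from $(0,8\pi]$ onto $[8\pi,16\pi)$. Every point of its graph is attained.

Now let $g$ be any metric, and choose $\alpha$ such that $\bl_1(g)=\alpha m(\alpha)$. If $\bl_2(g)\ge m(\alpha)$, then $g$ is a maximizer for this $\alpha$. By \eqref{eq:point}, we get $\bl_2(g)=m(\alpha)$. This proves that $\bl_2\le\mathsf f(\bl_1)$, and that the optimal metrics are exactly the maximizers above. They are metrics of revolution by Theorem \ref{th:symmetry}, and Theorem \ref{th:structure} follows from Proposition \ref{prop:shape}.

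\subsection{Filling the region}

To finish the proof of Theorem \ref{th:range}, we must reach the points below the graph. We regard a metric as a density with respect to the round area. The map $\Lambda\df(\bl_1,\bl_2)$ is continuous on the convex set of non-zero, non-negative densities in $L^2(\Sp^2)$.

\textbf{Step 1.} We reach the diagonal. Let $g$ be invariant under the icosahedral rotation group. If $\lambda_1(g)$ were simple, its eigenfunction would be invariant, because this group is perfect. On $\Sp^2$, the nodal set of a first eigenfunction is a simple closed curve \cite{Cheng}. The group would then act faithfully on a disc, preserving orientation, and so would be cyclic. This is absurd, hence $\bl_1(g)=\bl_2(g)$.

These metrics form a convex set containing the round one. Concentrating the area near an orbit makes $\bl_1$ arbitrarily small. So all points $(s,s)$ with $0<s\le8\pi$ are attained.

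\textbf{Step 2.} We build a loop around a point $P=(s_1,s_2)$ with $s_1<s_2<\mathsf f(s_1)$. Choose a non-round optimal metric $g$ with $\bl_1(g)>s_1$ and $\bl_2(g)>s_2$. Scale it so that $\lambda_2(g)=1$, and write $g=V(\di t^2+\di\varphi^2)$. We use four paths.

(a) \textit{From $g$ to a round metric, inside $\{\bl_1>s_1\}$.} Translate $t$ so that the first eigenfunction of $g$ vanishes at $t=0$, and let $\lambda\df\lambda_1(g)$. Consider the metrics of revolution for which
\[
\int|\nabla h|^2\ge\lambda\int h^2\di v
\]
holds whenever $h$ has zero mean on the circle $\{t=0\}$. These metrics satisfy $\lambda_1\ge\lambda$, and they form a convex set of densities. By separation of variables, this set contains $g$. It also contains the round metric with the same area and with equator $\{t=0\}$, because $\bl_1(g)\le8\pi$. We take the segment between these two metrics.

(b) \textit{From the round metric to a metric $g_1$ with $\bl_1(g_1)<s_1/2$, along the diagonal.} This is provided by Step 1.

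(c) \textit{From $g$ to a density $g_2$ with $\bl_1(g_2)<s_1/2$, inside $\{\bl_2>s_2\}$.} Let $\zeta$ be the invariant eigenfunction of $g$ with two zeros; its eigenvalue is at least $1$. Let $t_0$ be a critical point of $\zeta$ between these zeros. Define $V_L$ by inserting at $t_0$ an interval of length $L\ge0$ on which $V_L=0$. The area does not depend on $L$.

On each of the two half-lines bounded by $t_0$, the function $\zeta$ is a Neumann eigenfunction with one zero. So $Q_1$ has index at most one on each of them, and $\ind Q_1\le2$ for $V_L$. Next, the condition $Q^*\ge0$ means that the integral operator with kernel $\frac12\sqrt{V(t)}\,e^{-|t-t'|}\sqrt{V(t')}$ has norm at most $1$. Inserting the interval decreases this positive kernel, so the condition persists. Hence $\lambda_2(V_L)\ge1$ for all $L$. On the other hand, $\lambda_1(V_L)=O(1/L)$. We let $g_2\df V_L$ for $L$ large.

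(d) \textit{From $g_1$ to $g_2$, inside $\{\bl_1<s_1\}$.} Normalize both areas to $1$ and take the segment between them. Each density on it is at least $g_1/2$ or at least $g_2/2$. Therefore $\bl_1\le2\max\{\bl_1(g_1),\bl_1(g_2)\}<s_1$ along the segment.

\textbf{Step 3.} We conclude. The image of this loop under $\Lambda$ avoids $P$. Only the path (c) meets the ray $\{s_1\}\times[s_2,\infty)$, and this path goes from one side of the ray to the other within the half-plane $\{\bl_2>s_2\}$. So the image winds once around $P$.

Applying the heat semigroup of the round sphere for a short time gives a loop of smooth positive densities with the same winding number. This loop is contractible among smooth positive densities. Hence $P=\Lambda(g')$ for some smooth metric $g'$, and the proof of Theorem \ref{th:range} is complete. \qed

\end{document}
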